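\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\G{\Gamma}
\def\g{\gamma}
\def\bG{\mathbf G}
\def\fg{\mathfrak g}
\def\fm{\mathfrak m}
\def\fn{\mathfrak n}
\def\cO{\mathcal O}
\def\hM{\widehat M}
\def\GL{{\rm{GL}}}
\def\SL{{\rm{SL}}}
\def\aut{{\rm{Aut}}}
\def\out{{\rm{Out}}}
\def\tor{{\rm{Tor}}}
\def\tr{{\rm{tr}}}

\title{Actions of higher-rank lattices on finite complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\G$ be an irreducible lattice in a semisimple Lie group of real rank at least $2$ with no factors of type $A_1$. Let $d$ be the least dimension of a torus on which a finite-index subgroup of $\G$ acts by automorphisms with infinite image. If $\G$ acts by homeomorphisms, or by homotopy equivalences, on a compact manifold of dimension less than $d$ or a finite complex of dimension less than $d-1$, then its action on first homology has finite image. Both bounds are sharp.
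\end{abstract}
\maketitle

\section{Introduction}

The Zimmer programme predicts that higher-rank lattices have very few actions on compact spaces of small dimension (see \cite{Fi}). For smooth actions, Brown, Fisher and Hurtado \cite{BFH} have confirmed this in many cases. Much less is known about actions by homeomorphisms. Dimension one is understood \cite{DH}, and there are results for $\SL(n,\Z)$ in all dimensions that use torsion \cite{BV}, but these do not pass to subgroups of finite index.

For general lattices one has information about the action up to homotopy, in low dimensions. Homomorphisms to the mapping class group of a surface have finite image, by work of Farb, Kaimanovich and Masur \cite{FM,KM}. Bridson and Wade \cite{BW} proved the same for $\out(F_n)$, the group of homotopy classes of self-equivalences of a finite graph. Together with work of Farb and Shalen \cite{FS}, their theorem shows that a uniform higher-rank lattice acting on a closed orientable $3$--manifold acts through a finite group on its rational homology. Each of these proofs depends on a structure theory that is special to the dimension in question.

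In \cite{BW} the structure theory is needed only to control the action on first homology. The purpose of this article is to obtain that control in every dimension.

An \emph{action by homotopy equivalences} of a group $\G$ on a space $X$ is a homomorphism from $\G$ to the group of homotopy classes of homotopy equivalences $X\to X$. We write $d(\G)$ for the least $d$ such that some finite-index subgroup of $\G$ has a homomorphism to $\GL(d,\Z)$ with infinite image.

\begin{thmA}\label{thm}
Let $G$ be a connected semisimple Lie group of real rank at least $2$, with finite centre and with no factor that is compact or locally isomorphic to $\SL(2,\R)$ or $\SL(2,\C)$. Let $\G$ be an irreducible lattice in $G$. Suppose that $\G$ acts by homotopy equivalences on a connected finite complex $X$, and that its image in $\aut(H_1(X,\Q))$ is infinite. Then:
\begin{enumerate}
\item there is an integer $d\ge d(\G)$ such that $H_{d-1}(X,\Q)\ne0$ or $H_d(X,\Q)\neq 0$, and in particular $\dim X\ge d(\G)-1$;
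\item if $X$ is homotopy equivalent to a compact $n$--manifold, then $n\ge d(\G)$.
\end{enumerate}
\end{thmA}

Compact topological manifolds have the homotopy type of finite complexes, so we obtain a statement about continuous actions. It involves no regularity assumption and no invariant measure.

\begin{corA}\label{c:manifold}
Let $\G$ be as in Theorem \ref{thm} and let $M$ be a compact connected topological manifold with $\dim M<d(\G)$. For every homomorphism $\G\to{\rm{Homeo}}(M)$, the induced action on $H_1(M,\Q)$ factors through a finite group.
\end{corA}

Both bounds are attained in every commensurability class. Indeed, a finite-index subgroup of $\G$ acts on a torus of dimension $d(\G)$ and on the complement of its origin, which is homotopy equivalent to a complex of dimension $d(\G)-1$. For finite-index subgroups of $\SL(n,\Z)$ we have $d(\G)=n$. For uniform lattices $d(\G)$ is typically much larger: if $\G<\SL(n,\R)$ comes from a division algebra of prime degree $n\ge3$ over $\Q$, then $d(\G)=n^2-1$.

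The theorem also restricts automorphism groups about which little else is known.

\begin{corA}\label{c:group}
Let $\G$ be as in Theorem \ref{thm} and let $\Pi$ be a residually torsion-free nilpotent group. Suppose that $\Pi$ is the fundamental group of an aspherical finite complex of dimension less than $d(\G)-1$, or of an aspherical compact manifold of dimension less than $d(\G)$. Then every homomorphism $\G\to\aut(\Pi)$ has finite image.
\end{corA}

We always have $d(\G)\ge3$, so Theorem \ref{thm} applies to graphs and surfaces. The Torelli subgroups in these cases are residually torsion-free nilpotent (see \cite{BL} and \cite[Section 2.2]{BW}). For the lattices that we consider, we therefore obtain new proofs of the theorems of Bridson--Wade and Farb--Kaimanovich--Masur.

Earlier extensions of those theorems treat particular families of groups by means of their geometry. These include right-angled Artin groups \cite{Wa}, hyperbolic and relatively hyperbolic groups \cite[Appendix]{Ha}, \cite{GHL}, and Bestvina--Brady groups \cite{Lei}. For actions on general compact spaces, the closest results that we know are those of Fisher and Whyte \cite{FW} and of Brown, Rodriguez Hertz and Wang \cite{BRW}. Under additional hypotheses they construct a continuous equivariant map to a torus or nilmanifold. Such a map does not by itself bound the dimension, since continuous maps can raise dimension.

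We deduce Theorem \ref{thm} from a statement about modules. Suppose that $\G$ acts on a free abelian group $A$ of finite rank. An \emph{equivariant module} is a finitely generated $\Z[A]$--module $M$ on which $\G$ acts additively, with $\g(am)=\g(a)\g(m)$ for $a\in A$ and $m\in M$.

\begin{thmA}\label{t:module}
Let $\G$ be as in Theorem \ref{thm}. Suppose that every finite-index subgroup of $\G$ acts irreducibly and non-trivially on $A\otimes\Q$. If $M$ is an equivariant module and $M\otimes\Q$ is a reflexive $\Q[A]$--module, then $M\otimes\Q$ is projective.
\end{thmA}

Here is an outline of the proof. We regard $M$ as a sheaf on the torus of characters of $A$. By superrigidity, its fibres at torsion points are algebraic representations. In Section \ref{s:padic} a $p$--adic argument shows that all of these representations have the same trace form. This fixes the sum of the squares of the Lyapunov exponents of an element $\g\in\G$ along its periodic orbits. In Section \ref{s:plane} we show that the analogous sum is strictly smaller on a plane through a singular point of $M$. In Section \ref{s:orbits} we reach a contradiction by constructing periodic orbits that follow this plane for a definite proportion of their length. Finally, in Section \ref{s:chain} we apply Theorem \ref{t:module} to the homology of an abelian cover of $X$.

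Several steps adapt known ideas. The growth condition on distributions in Section \ref{s:padic} is that of Amice and V\'elu \cite{AV}. Section \ref{s:plane} combines Horrocks's restriction argument \cite{Ho} with a local form of the inequality between the second Chern class and the splitting type of a vector bundle (cf.~\cite{EF}). Lemma \ref{l:haar} is a variant of Kalinin's periodic approximation theorem \cite{Ka}. Its proof uses the idea of the avalanche principle \cite{GoS} and a Diophantine estimate in the style of Katznelson \cite{Kz}. The last step is modelled on the acyclicity lemma of Peskine and Szpiro \cite{PS}.

\section{Proofs}\label{s:proofs}

We may pass to finite-index subgroups of $\G$ whenever convenient. By Margulis's arithmeticity theorem we may thus assume that there is a homomorphism $\G\to\bG(\Q)$ with finite kernel and arithmetic image, where $\bG$ is a connected, simply connected, $\Q$--almost simple group. We omit this homomorphism from the notation, and write $\fg$ for the Lie algebra of $\bG$. By hypothesis, each simple factor of $\fg\otimes\C$ has rank at least $2$. We use two standard facts.

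\begin{itemize}
\item[(D)] Every finite-index subgroup of $\G$ is Zariski dense in $\bG$, and its closure in $\bG(\Q_p)$ is open for each prime $p$.
\item[(S)] Every finite-dimensional representation over $\Q$ of a finite-index subgroup of $\G$ agrees, on a further subgroup of finite index, with an algebraic representation of $\bG$.
\end{itemize}

The first follows from Borel density and strong approximation \cite[Theorems 4.10 and 7.12]{PR}. The second is Margulis superrigidity \cite[Theorem VIII.B]{Ma}; the finite kernel causes no difficulty, because finitely generated linear groups over $\Q$ are virtually torsion-free. By (D), the algebraic representation in (S) is unique and is functorial for equivariant linear maps. Restriction of scalars then shows that (S) also holds over number fields.

Until Section \ref{s:chain} we fix $A$ and $M$ as in Theorem \ref{t:module}. We may assume that $\G$ acts on $V=A\otimes\Q$ through a non-trivial $\Q$--irreducible representation of $\bG$. Let $d=\dim V$.

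\begin{lemma}\label{l:orbit}
For every prime $p$ and every non-zero $v\in V\otimes\Q_p$, the subspace $(\fg\otimes\Q_p)v$ has dimension at least $3$. In particular $d\ge3$.
\end{lemma}

\begin{proof}
We may work over an algebraic closure. There are no non-zero invariant vectors, so for some simple factor $\bG_1$ the vector $v$ has a non-zero component $v_1$ in a non-trivial irreducible $\bG_1$--module. The closure of the orbit of $[v_1]$ in projective space contains the orbit of the highest weight line. This is a flag variety of $\bG_1$, so it has dimension at least $2$. If the two orbits are different, then the orbit of $[v_1]$ has dimension at least $3$. If they coincide, then $\bG_1v_1$ is the punctured cone on the flag variety, and again has dimension at least $3$.
\end{proof}

Let $\T={\rm{Hom}}(A,\C^\times)$, with the action $(\g x)(a)=x(\g^{-1}a)$. For $x\in\T$ let $\C_x$ be the corresponding $\Z[A]$--module, and let $M(x)=M\otimes_{\Z[A]}\C_x$ be the fibre of $M$ at $x$. Each $\g\in\G$ induces an isomorphism $M(x)\to M(\g x)$.

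\begin{lemma}\label{l:bergman}
Every proper, Zariski closed, $\G$--invariant subset of $\T$ is a finite set of torsion points.
\end{lemma}

\begin{proof}
Bergman \cite{Be} proved that if every finite-index subgroup of a group acts irreducibly on $A\otimes \Q$, then each non-zero invariant ideal of $\C[A]$ has finite codimension. So the subset is finite. A point that is fixed by a finite-index subgroup $\Lambda$ is a character of the group of coinvariants $A_\Lambda$, which is finite.
\end{proof}

In particular, the set $Z\subset\T$ where $M\otimes\C$ is not locally free is a finite set of torsion points. We must show that it is empty.

\subsection{The fibres at torsion points}\label{s:padic}

Let $\zeta\in\T$ be a torsion point. Its stabiliser has finite index in $\G$ and acts on the spaces $\tor_j^{\Z[A]}(M,\C_\zeta)$. These are defined over a number field, and only finitely many are non-zero. By (S) they are algebraic representations of $\bG$. Define a quadratic form on $\fg$, with coefficients in $\overline\Q$, by
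\[
q_\zeta(Y)=\sum_j(-1)^j\,\tr\big(Y^2\mid \tor_j^{\Z[A]}(M,\C_\zeta)\big).
\]
For $\g\in\G$, the representations at $\zeta$ and $\g\zeta$ differ by an inner automorphism of $\bG$, so they are isomorphic. Hence
\begin{equation}\label{e:inv}
q_{\g\zeta}=q_\zeta.
\end{equation}

\begin{proposition}\label{p:constant}
The form $q_\zeta$ does not depend on $\zeta$.
\end{proposition}

\begin{proof}
Fix a prime $p$, an embedding $\overline\Q\to\overline\Q_p$, and a torsion point $\zeta_0$ of order prime to $p$. It is enough to show that $q_{\zeta_0\zeta}=q_{\zeta_0}$ whenever the order of $\zeta$ is a power of $p$.

Let $\cO$ be the unramified extension of $\Z_p$ generated by the values of $\zeta_0$. Replace $\G$ by the stabiliser of $\zeta_0$, and let $M'$ be $M\otimes\cO$ with $a\in A$ acting as $\zeta_0(a)^{-1}a$. The action of $\G$ on $M'$ is still semilinear, and the Tor groups of $M'$ at $\zeta$ are those of $M$ at $\zeta_0\zeta$, up to extension of scalars. Localise $\cO[A]$ at the maximal ideal $\fn$ generated by $p$ and the elements $a-1$. This gives a regular local ring, over which the localisation of $M'$ has a finite minimal free resolution $P$.

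Let $\g\in\G$ be close enough to the identity in $\bG(\Q_p)$ that $Y=\log\g\in\fg\otimes\Q_p$ is defined. Lift $\g$ to a semilinear chain map $f:P\to P$. By minimality, $f$ is an automorphism. After replacing $\g$ and $f$ by a power, and $Y$ by the corresponding multiple, we may assume that $\g$ acts trivially on $A/pA$ and that $f$ acts trivially on the finite group $P/\fn P$. Then on $\overline P=P/pP$ the additive map $f-1$ sends $\fn^i\overline P$ into $\fn^{i+1}\overline P$. Therefore
\[
(f^{p^k}-1)\overline P=(f-1)^{p^k}\overline P\subset\fn^{p^k}\overline P\qquad\text{for all }k.
\]

For $n\ge1$ let $P_n=P\otimes\cO[A/p^nA]$, and put $k=n+d+1$. The ideal $\fn^{dp^n}$ maps to zero in $(\cO/p)[A/p^nA]$. Thus $f^{p^{k-1}}$ induces an $\cO[A/p^nA]$--linear automorphism of $P_n$ that is the identity modulo $p$. Its $p$th power $F$ is the identity modulo $p^2$, so the series for $\log F$ converges to an endomorphism of $P_n$. Taking traces over $\cO[A/p^nA]$, set
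\begin{equation}\label{e:mu}
\mu_n=p^{-2k}\sum_j(-1)^j\,\tr\big((\log F)^2\mid (P_n)_j\big)\ \in\ p^{-2(n+d+1)}\,\cO[A/p^nA].
\end{equation}

Let $\zeta$ be a character of $A/p^nA$. We can compute $\zeta(\mu_n)$ on the homology of $P_n\otimes_\zeta\overline\Q_p$, which consists of the Tor groups at $\zeta_0\zeta$. On these, $F$ acts as $\g^{p^k}$. Some power of this element acts through the algebraic representation, so $\log F$ acts as $p^kY$. Hence
\begin{equation}\label{e:fourier}
\zeta(\mu_n)=q_{\zeta_0\zeta}(Y).
\end{equation}
It follows that $\mu_{n+1}$ maps to $\mu_n$. So there is a finitely additive function $\mu$ on the compact open subsets of $A_p=A\otimes\Z_p$ such that $\mu(a+p^nA_p)$ is the coefficient of $a$ in $\mu_n$. By \eqref{e:inv} and \eqref{e:fourier}, $\mu$ is invariant under $\G$, and hence under an open subgroup of $\bG(\Q_p)$. By \eqref{e:mu}, we have $|\mu(a+p^nA_p)|_p=O(p^{2n})$.

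Let $B\subset A_p$ be a ball that does not contain $0$, and choose an open pro-$p$ subgroup $U<\bG(\Q_p)$ preserving $A_p$, $B$ and $\mu$. Given $a\in B$, Lemma \ref{l:orbit} provides $Y_1,Y_2,Y_3\in\fg\otimes\Q_p$ such that the map $(t_1,t_2,t_3)\mapsto\exp(\sum t_iY_i)a'$ is bi-Lipschitz near the origin, uniformly for $a'$ near $a$. As $B$ is compact, there is a constant $c$ such that, for large $n$, every orbit of $U$ on the cosets of $p^nA_p$ in $B$ has at least $p^{3n-c}$ elements. The size of each orbit is a power of $p$. Summing over the orbits gives
\[
|\mu(B)|_p=O(p^{-3n}p^{2n}),
\]
and so $\mu(B)=0$.

Thus each $\mu_n$ is a multiple of the identity element of the group ring, and \eqref{e:fourier} gives $q_{\zeta_0\zeta}(Y)=q_{\zeta_0}(Y)$. By (D), the elements $\log\g$ are dense in a neighbourhood of $0$ in $\fg\otimes\Q_p$. The two forms are therefore equal.
\end{proof}

We write $q$ for this common form.

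\subsection{Restricting to a plane}\label{s:plane}

Near the identity we write points of $\T$ as $e^\theta$, with $\theta\in V^*\otimes\C$. The completed local ring at the identity is the ring $S$ of power series in $\theta$. Let $\fm$ be its maximal ideal, and let $\hM=M\otimes_{\Z[A]}S$. This module is reflexive, and is locally free away from $\fm$.

By (S), each $\hM/\fm^j\hM$ carries an algebraic representation $\rho_j$ of $\bG$. By functoriality these representations are compatible and semilinear. For $\g\in\G$, the operator $\rho_j(\g)^{-1}\g$ is $S$--linear, commutes with $\bG$ and has finite order. If it is trivial for $j=1$, then it is unipotent, hence trivial, for every $j$. After passing to a finite-index subgroup, we may therefore assume that the action of $\G$ on $\hM$ is the restriction of a semilinear action of $\bG(\C)$ that is algebraic on each $\hM/\fm^j\hM$.

We now choose an element of $\G$ that is semisimple in $\bG$ and has an eigenvalue on $V$ of modulus different from $1$. Such an element exists: otherwise Kronecker's theorem would bound the orders on $V$ of all the semisimple elements of $\G$, which form a Zariski dense subset of $\bG$.

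Consider the compact subtori of $\T$ that are invariant under a power of this element, and on whose Lie algebra that power has an eigenvalue of modulus different from $1$. Let $K$ be one of least dimension. From now on $\g$ denotes a power of our element that preserves $K$. By minimality and semisimplicity, every positive power of $\g$ acts irreducibly on $\widehat K\otimes\Q$, where $\widehat K$ is the character group. In particular no eigenvalue of $\g$ on $\widehat K$ is a root of unity, so $\g$ acts ergodically on $K$.

Write the real Jordan decomposition of $\g$ in $\bG(\R)$ as $\g=\omega\exp(H)$. Thus $\omega$ commutes with $H$ and lies in a compact subgroup, while $H$ is diagonalisable with real eigenvalues in every algebraic representation. Put
\[
Q=q(H).
\]Since $\g$ has determinant $\pm1$ on $K$, there are non-zero vectors $u,v$ in the Lie algebra of $K$ and numbers $\alpha,\beta>0$ with $Hu=-\alpha u$ and $Hv=\beta v$. Extend $u,v$ to a basis of $V^*\otimes\C$ consisting of eigenvectors of $H$. Let $x_1,\dots,x_d$ be the dual coordinates, and write $Hx_i=a_ix_i$. Then $a_1=\alpha$ and $a_2=-\beta$.

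Let $S_i=\C[[x_1,\dots,x_i]]$. Put $N_d=\hM$ and, for $3\le i\le d$, let $N_{i-1}$ be the double dual of the $S_{i-1}$--module $N_i/x_iN_i$. Each $N_i$ is reflexive and is locally free away from the maximal ideal. As $N_i$ has depth at least $2$, we have exact sequences
\[
0\to N_i/x_iN_i\to N_{i-1}\to L_{i-1}\to0
\]
in which $L_{i-1}$ has finite length. The Zariski closure of $\exp(\R H)$ is an algebraic torus. It acts on all of these modules, algebraically modulo each power of the maximal ideal. Hence they are generated by eigenvectors of $H$, and eigenvectors can be lifted along surjections.

A reflexive module over $S_2$ is free. Let $f_1,\dots,f_r$ be a basis of $N_2$ consisting of eigenvectors of $H$, and let $w=(w_1,\dots,w_r)\in\R^r$ be the list of eigenvalues. We use $|\cdot|$ for the Euclidean norm on $\R^r$.

\begin{proposition}\label{p:deficit}
If $\hM$ is not free, then $|w|^2<Q$.
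\end{proposition}

\begin{proof}
For an $S_i$--module $N$ with an action as above, set
\[
\chi_N(t)=\sum_j(-1)^j\,\tr\big(e^{tH}\mid\tor_j^{S_i}(N,\C)\big).
\]
This is additive on short exact sequences. It is unchanged when we pass from the $S_i$--module $N_i$ to the $S_{i-1}$--module $N_i/x_iN_i$. If $L$ has finite length over $S_i$, the Koszul complex gives
\[
\chi_L(t)=\tr(e^{tH}\mid L)\prod_{l\le i}(1-e^{ta_l}).
\]
Hence $\chi''_L(0)=0$ if $i\ge3$, and $\chi''_L(0)=2a_1a_2\dim L$ if $i=2$. Now $\chi_{\hM}''(0)=Q$ and $\chi_{N_2}''(0)=|w|^2$, so
\[
|w|^2=Q-2\alpha\beta\dim L_2 .
\]

It remains to show that if $L_2=0$ then $\hM$ is free. If $L_2=0$ then $N_3/x_3N_3$ is free, so $N_3$ is free. Suppose that $i\ge4$ and that $N_{i-1}$ is free. Then $H^2_\fm(N_i/x_iN_i)=H^2_\fm(N_{i-1})=0$, so multiplication by $x_i$ is surjective on the local cohomology module $H^2_\fm(N_i)$. This module has finite length by local duality, so it vanishes. Since also $H^1_\fm(N_i)=0$, we get $L_{i-1}=H^1_\fm(N_i/x_iN_i)=0$. Thus $N_i/x_iN_i$ is free, and so is $N_i$. The result follows by induction.
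\end{proof}

\subsection{Periodic orbits}\label{s:orbits}

A choice of $s$ generators for $M$ presents each fibre $M(x)$ as a quotient of $\C^s$. We identify $M(x)$ with the orthogonal complement of the relations. For $x\in K\smallsetminus Z$ the fibre has dimension $r$. Let
\[
B_n(x):M(x)\to M(\g^nx)
\]
be the map induced by $\g^n$, extended by zero to an $s\times s$ matrix. Let $\sigma_n(x)\in\R^r$ list the logarithms of its non-zero singular values in decreasing order.

The actions of $\g^{\pm1}$ on the generators are given by matrices over $\Z[A]$, and these are bounded on $K$. Hence $|\sigma_n(x)|=O(n)$ uniformly in $x$. We also have the usual inequality
\begin{equation}\label{e:subadd}
|\sigma_{m+n}(x)|\le|\sigma_m(\g^nx)|+|\sigma_n(x)|,
\end{equation}
which is the triangle inequality in the symmetric space of $\GL(r,\C)$.

The orthogonal projection onto $M(x)$ is a rational function of the entries of a presentation matrix and their conjugates. Its denominator is the sum of the squared moduli of the minors of size $s-r$. By the Nullstellensatz, this sum is bounded below by a constant times a power of the distance from $x$ to $Z$. So the derivative of $B_1$ is bounded by a constant times a negative power of that distance. Multiplying along an orbit, we obtain a constant $C_0$ with the following property.

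\begin{itemize}
\item[(L)] Suppose that $1\le n\le R$ and that $x,\g x,\dots,\g^nx$ are at distance at least $e^{-R}$ from $Z$. If $x'\in K$ is within $e^{-C_0R}$ of $x$, then $|\sigma_n(x)-\sigma_n(x')|\le1$.
\end{itemize}

Let $K_L$ be the group of fixed points of $\g^L$ in $K$. It is finite, so it consists of torsion points. For $x\in K_L\smallsetminus Z$, let $\ell(x)\in\R^r$ list the logarithms of the moduli of the eigenvalues of $\g^L$ on $M(x)$, in decreasing order. A power of $\g^L$ acts algebraically on $M(x)$, and the higher Tor groups at $x$ vanish. Hence Proposition \ref{p:constant} and Weyl's inequalities between eigenvalues and singular values give
\begin{equation}\label{e:periodic}
L\sqrt Q=|\ell(x)|\le|\sigma_L(x)|\qquad\text{for all }x\in K_L\smallsetminus Z.
\end{equation}

We need to know how the groups $K_L$ are distributed. Let $g$ be the automorphism of $\widehat K$ dual to $\g$, written additively, and let $\xi_1,\dots,\xi_h$ be its eigenvalues. Because $g$ is irreducible, there are eigencoordinates $m\mapsto(m_1,\dots,m_h)$ on $\widehat K$ given by the conjugates of an algebraic integer. Thus
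\begin{equation}\label{e:norm}
\prod_i|m_i|\ge1\qquad\text{for all non-zero }m\in\widehat K.
\end{equation}
The annihilator of $K_L$ is $(g^L-1)\widehat K=(g^{-L}-1)\widehat K$.

Fix a small $c_0>0$, and say that $L$ is \emph{good} if $|\xi_i^L-1|\ge c_0$ for every $\xi_i$ of modulus $1$. No $\xi_i$ is a root of unity, so for small enough $c_0$ any $h+1$ consecutive integers include a good one. By \eqref{e:norm} there is $c>0$ such that, for large good $L$, every non-zero element of $(g^L-1)\widehat K$ has norm at least $e^{cL}$. By the transference theorem for dual lattices, every point of $K$ is then within $O(e^{-cL})$ of $K_L$.

Let $\lambda\in\R^r$ be the vector of Lyapunov exponents for Haar measure on $K$. By the Furstenberg--Kesten theorem, $\sigma_n/n\to\lambda$ almost everywhere.

\begin{lemma}\label{l:haar}
$|\lambda|\le\sqrt Q$.
\end{lemma}

\begin{proof}
Fix an integer $b$ much larger than $C_0/c$. For large $n$ choose a good $L=bn+O(1)$, and divide $\Z/L$ into $b$ consecutive blocks of length $n+O(1)$.

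The point of $K_L$ nearest to a Haar-random point $y$ is uniformly distributed in $K_L$. With probability tending to $1$, the first $3n$ iterates of $y$ stay at distance at least $e^{-3n}$ from $Z$. So (L) shows that $\sigma_{n'}/n'\to\lambda$ in probability for the uniform measure on $K_L$, whenever $n'=n+O(1)$ or $n'=2n+O(1)$. This measure is $\g$--invariant and $b$ is fixed. We can therefore find $x\in K_L\smallsetminus Z$ such that the following holds along its orbit. The matrix $D_i$ of each block has logarithmic singular values $n\lambda+o(n)$, and each product $D_{i+1}D_i$ has logarithmic singular values $2n\lambda+o(n)$. Here $i\in\Z/b$.

Suppose that $j=r$ or $\lambda_j>\lambda_{j+1}$, and put $\Lambda_j=\lambda_1+\dots+\lambda_j$. There are $\delta>0$ and unit vectors $y_i,z_i$ such that
\[
\textstyle\bigwedge^jD_i=e^{n\Lambda_j+o(n)}\big(y_iz_i^*+O(e^{-\delta n})\big).
\]
The estimate for $D_{i+1}D_i$ gives $|z_{i+1}^*y_i|=e^{-o(n)}$. Multiplying around the cycle, we find that the trace of $\bigwedge^jB_L(x)$ has modulus $e^{L\Lambda_j+o(n)}$, and its norm has the same form. So the sum of the first $j$ entries of $\ell(x)$ is $L\Lambda_j+o(L)$.

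Now apply the Cauchy--Schwarz inequality to each maximal set of indices on which $\lambda$ is constant. This gives $|\ell(x)|\ge L|\lambda|-o(L)$, and the lemma follows from \eqref{e:periodic}.
\end{proof}

Next we examine orbits that pass close to the identity along the plane of Section \ref{s:plane}. For large $\tau$ consider the small square
\[
\Sigma_\tau=\{e^\theta \mid \theta=e^{-\tau}(t_1u+t_2v),\ 1\le t_1,t_2\le2\}\subset K.
\]
Given $0<\eta<1/2$, put
\[
n_-=\lfloor(1-\eta)\tau/\alpha\rfloor,\qquad n_+=\lfloor(1-\eta)\tau/\beta\rfloor,\qquad n=n_-+n_+ .
\]

\begin{lemma}\label{l:passage}
There is a constant $C_1$, independent of $\eta$, such that for all large $\tau$ and all $x\in K$ within $e^{-C_1\tau}$ of $\Sigma_\tau$ we have $x\notin Z$ and
\[
|\sigma_n(\g^{-n_-}x)|\le n|w|+C_1\eta\tau .
\]
\end{lemma}

\begin{proof}
Let $x=e^\theta\in\Sigma_\tau$. For $-n_-\le t\le n_+$, the norm of $\g^t\theta$ lies between constant multiples of $e^{-\tau}$ and $e^{-\eta\tau}$. By (L), it is enough to prove the estimate for such $x$.

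Let $J=(x_3,\dots,x_d)$. The map $\hM/J\hM\to N_2$ has kernel and cokernel of finite length. Choose $k_0$ so that $\fm^{k_0}$ kills both, and let $k=2k_0$. Lift $x_1^{k_0}f_i$ and $x_2^{k_0}f_i$ to eigenvectors of $H$ in $\hM$, and multiply the lifts by $x_1^{k_0}$ and $x_2^{k_0}$ respectively. We obtain elements $m_i^-,m_i^+\in\hM$ with $Hm_i^-=(w_i+k\alpha)m_i^-$ and
\begin{gather}
x_2^km_i^--x_1^km_i^+\in J\hM,\label{e:glue}\\
x_1^{2k}\hM\subset\textstyle\sum_i Sm_i^-+J\hM,\qquad x_2^{2k}\hM\subset\sum_i Sm_i^++J\hM.\label{e:span}
\end{gather}

These are formal power series, so we evaluate their jets. Fix a large integer $j$, and choose a linear right inverse to $M\otimes\C\to\hM/\fm^j\hM$. For $m\in\hM$ and small $\theta'$, let $m(\theta')$ be the value at $e^{\theta'}$ of the resulting representative of $m$. For $f\in S$, let $f(\theta')$ be the value of its Taylor polynomial of degree less than $j$. Then
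\begin{align*}
(fm)(\theta')&=f(\theta')m(\theta')+O(\|f\|\,\|m\|\,|\theta'|^j),\\
B_1(e^{\theta'})\,m(\theta')&=(\g m)(\g\theta')+O(\|m\|\,|\theta'|^j),
\end{align*}
where $\|\cdot\|$ denotes a norm on the jets. Here and below the implied constants may depend on $j$. The powers of $\omega$ are uniformly bounded on the jets.

Put $\theta_-=\exp(-n_-H)\theta$ and $\theta_+=\exp(n_+H)\theta$. The ideal $J$ vanishes at these points. Both $x_1(\theta_-)$ and $x_2(\theta_+)$ are comparable to $e^{-\eta\tau}$, and $x_1(\theta_+)=e^{-n\alpha}x_1(\theta_-)$. The orbit segment runs from $\omega^{-n_-}\theta_-$ to $\omega^{n_+}\theta_+$. In the fibres at its two ends consider the vectors
\[
E_i^-=(\omega^{-n_-}m_i^-)(\omega^{-n_-}\theta_-),\qquad E_i^+=(\omega^{n_+}m_i^+)(\omega^{n_+}\theta_+).
\]
They are bounded. Apply the appropriate power of $\omega$ to \eqref{e:span} and evaluate. If $j>2k$, this shows that each family is a basis of its fibre, and that unit vectors have coordinates $O(e^{2k\eta\tau})$ in it.

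Since $m_i^-$ is an eigenvector of $H$, we have
\[
\g^n\omega^{-n_-}m_i^-=e^{n(w_i+k\alpha)}\omega^{n_+}m_i^- .
\]
Iterate the estimate for $B_1$ along the segment, and then use \eqref{e:glue} to replace $m_i^-$ by $m_i^+$. The result is
\[
B_n(\g^{-n_-}x)E_i^-=e^{nw_i}\left(\frac{x_1(\theta_-)}{x_2(\theta_+)}\right)^{k}E_i^++O(e^{C\tau-j\eta\tau}),
\]
where $C$ does not depend on $j$. If $j$ is large enough in terms of $\eta$, the error term is negligible compared with every $e^{nw_i-2k\eta\tau}$. So, after reordering $w$, each entry of $\sigma_n(\g^{-n_-}x)$ differs from the corresponding entry of $nw$ by at most $2k\eta\tau+O(1)$. The integer $k$ does not depend on $\eta$, so this proves the lemma.
\end{proof}

We now close up these segments so that the rest of the orbit is equidistributed on average.

\begin{lemma}\label{l:closing}
Let $C_2$ be sufficiently large in terms of $C_1$. For each large $\tau$ choose a good $L=C_2\tau+O(1)$, and let $I$ be the set of integers $t\in(-L/2,L/2]$ with
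\[
t\ge(1+\eta)\tau/\beta\quad\text{or}\quad t\le-(1+\eta)\tau/\alpha .
\]
There are probability measures $\nu_\tau$, supported on the points of $K_L$ within $e^{-C_1\tau}$ of $\Sigma_\tau$, such that $\frac1{|I|}\sum_{t\in I}\g^t_*\nu_\tau$ converges weakly to Haar measure as $\tau\to\infty$.
\end{lemma}

\begin{proof}
Let $\varepsilon=e^{-C_1\tau}$. Let $\kappa$ be the uniform probability measure on $\Sigma_\tau$. Let $\varphi$ be the probability density on the $\varepsilon$--ball in $K$ obtained by rescaling a fixed smooth bump function. Then
\begin{equation}\label{e:tail}
\sum_{|m|>\varepsilon^{-2}}|\widehat\varphi(m)|\longrightarrow0\qquad\text{as }\tau\to\infty.
\end{equation}
Let $\nu$ be the uniform probability measure on $K_L$ multiplied by the function $\kappa*\varphi$. For $\psi\in\widehat K$, Poisson summation expresses $\widehat\nu(\psi)$ as the sum of $\widehat\kappa(m)\widehat\varphi(m)$ over all $m\in\psi+(g^L-1)\widehat K$.

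Fix $\psi$ and let $|t|\le L/2$. We claim that, for large $\tau$, the coset $g^t\psi+(g^L-1)\widehat K$ contains no element of norm at most $\varepsilon^{-2}$ except possibly $g^t\psi$. Suppose that $t\ge0$ and that $g^t\psi+(g^L-1)m$ is such an element. Then $|m_i|=O(\varepsilon^{-2})$ if $|\xi_i|\le1$, because $L$ is good, and $|m_i|=O(\varepsilon^{-2}|\xi_i|^{-L/2})$ if $|\xi_i|>1$. For large $C_2$ the product of these bounds tends to $0$, so $m=0$ by \eqref{e:norm}. The case $t\le 0$ is the same, with $g^{-1}$ in place of $g$.

Taking $\psi=0$ and using \eqref{e:tail}, we see that the total mass of $\nu$ tends to $1$. Let $\nu_\tau$ be its normalisation. For fixed $\psi\ne0$ we obtain
\[
|\widehat{\nu_\tau}(g^t\psi)|\le|\widehat\kappa(g^t\psi)|+o(1),
\]
uniformly for $|t|\le L/2$.

Regard $\psi$ as a linear function on the Lie algebra of $K$. Integrating over $\Sigma_\tau$ in the direction of $v$ gives
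\[
|\widehat\kappa(g^t\psi)|=O\big(e^{\tau-\beta t}/|\psi(\omega^tv)|\big).
\]
The function $t\mapsto\psi(\omega^tv)$ does not vanish identically on any arithmetic progression, because all powers of $g$ are irreducible. It extends to a real-analytic function on the closure of $\langle\omega\rangle$, which is therefore not identically zero on any component. By unique ergodicity of translation by $\omega$ on this closure, only $o(\tau)$ of the integers $t\in I$ satisfy $|\psi(\omega^tv)|<1/\tau$. For every other positive $t\in I$, the coefficient above is $O(\tau e^{-\eta\tau})$. Negative $t$ are treated in the same way, using $u$. Hence every non-trivial Fourier coefficient of $\frac1{|I|}\sum_{t\in I}\g^t_*\nu_\tau$ tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:module}]
Suppose that the identity of $\T$ lies in $Z$. Then $\hM$ is not free, so $|w|<\sqrt Q$ by Proposition \ref{p:deficit}. Let $\delta>0$. By Lemma \ref{l:haar} and dominated convergence, there is an integer $l$ such that
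\[
\frac1l\int_K|\sigma_l|\le\sqrt Q+\delta .
\]

Let $x$ lie in the support of $\nu_\tau$. Modulo $L$, the set $I$ is an interval. Its complement consists of the $n$ times covered by Lemma \ref{l:passage} and $O(\eta\tau)$ others. Cut $I$ into blocks of length $l$, and average over the $l$ possible positions of the cuts. By \eqref{e:periodic}, \eqref{e:subadd} and Lemma \ref{l:passage}, for large $\tau$ we have
\[
L\sqrt Q\le|\sigma_L(\g^{-n_-}x)|\le n|w|+C_3\eta\tau+\frac1l\sum_{t\in I}|\sigma_l(\g^tx)|+O(l),
\]
where $C_3$ is independent of $\eta$ and $\delta$.

The function $|\sigma_l|$ is bounded, and is continuous outside a finite set. Integrating against $\nu_\tau$ and applying Lemma \ref{l:closing}, we get
\[
L\sqrt Q\le n|w|+C_3\eta\tau+(L-n)(\sqrt Q+\delta)+o(\tau).
\]
Divide by $\tau$ and let $\tau\to\infty$. This gives
\[
(1-\eta)\Big(\frac1\alpha+\frac1\beta\Big)\big(\sqrt Q-|w|\big)\le C_3\eta+C_2\delta,
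\]
which is false when $\eta$ and $\delta$ are small. Hence $M\otimes\C$ is locally free at the identity.

To finish, choose a finite-index characteristic subgroup $A'<A$ on which every character in $Z$ is trivial. The ring $\Q[A]$ is a finite \'etale extension of $\Q[A']$, and $M$ satisfies our hypotheses as a module over $\Z[A']$. By what we have proved, $M\otimes\C$ is locally free over $\C[A']$ at the identity. It is therefore locally free over $\C[A]$ at each point of $Z$. So $Z$ is empty.
\end{proof}

\subsection{The homology of abelian covers}\label{s:chain}

\begin{proof}[Proof of Theorem \ref{thm}]
By (S), we may assume that $\G$ acts on $H_1(X,\Q)$ through an algebraic representation of $\bG$. This representation is non-trivial and completely reducible, so it has a non-trivial irreducible quotient $V$. Let $A\subset V$ be the image of $H_1(X,\Z)$ and let $d$ be its rank. Then $d\ge d(\G)$, and $d\ge3$ by Lemma \ref{l:orbit}.

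Let $\widehat X\to X$ be the connected cover with deck group $A$, and let $W_i=H_i(\widehat X,\Z)$. Each $W_i$ is a finitely generated $\Z[A]$--module. A homotopy equivalence representing $\g\in\G$ lifts to $\widehat X$. The lift induces a $\g$--semilinear automorphism of $W_i$, which is well defined up to multiplication by an element of $A$. So the locus where $W_i\otimes\C$ is not locally free is $\G$--invariant, and is finite by Lemma \ref{l:bergman}.

Let $W_i^*={\rm{Hom}}_{\Z[A]}(W_i,\Z[A])$. Multiplication by elements of $A$ commutes with every endomorphism of $W_i^*$. Conjugation therefore defines a genuine action of $\G$ on ${\rm{End}}_{\Z[A]}(W_i^*)$, and makes it an equivariant module. This module is reflexive, so by Theorem \ref{t:module} it becomes projective after tensoring with $\Q$. Auslander and Goldman \cite[Theorem 4.4]{AG} proved that a finitely generated reflexive module over a regular domain is projective if its endomorphism ring is projective. Hence $W_i^*\otimes\Q$ is projective, and so is $W_i^{**}\otimes\Q$.

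Let $R$ be the localisation of $\Q[A]$ at its augmentation ideal. It is a regular local ring of dimension $d$; we now write $\fm$ for its maximal ideal. Put $U_i=W_i\otimes_{\Z[A]}R$. We have shown that $U_i^{**}$ is free and that $U_i\to U_i^{**}$ has kernel and cokernel of finite length. Consequently
\begin{equation}\label{e:vanish}
H^j_\fm(U_i)=0\qquad\text{for }2\le j\le d-1\text{ and all }i.
\end{equation}

The cellular chain complex of $\widehat X$, tensored with $R$, is homotopy equivalent to a minimal complex $C$ of free $R$--modules. The rank of $C_i$ is $\dim H_i(X,\Q)$, and $H_i(C)=U_i$. Consider the spectral sequence
\[
E_2^{j,-i}=H^j_\fm(U_i)\ \Longrightarrow\ H^{j-i}_\fm(C).
\]
We have $E_2^{0,0}=U_0=\Q$, and no differential arrives at this term. The differential that leaves it on page $k\ge2$ lands in a subquotient of $H^k_\fm(U_{k-1})$. By \eqref{e:vanish}, this can be non-zero only when $k=d$.

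So either $U_{d-1}\neq0$, or $H^0_\fm(C)\ne0$. In the first case $C_{d-1}\ne0$. In the second case $C_d\ne0$, because the local cohomology of a free module is concentrated in degree $d$. This proves (1).

Finally, suppose that $X$ is homotopy equivalent to a compact manifold of dimension $n<d$. Then $C_d=0$. Moreover $\widehat X$ is homotopy equivalent to a connected non-compact $n$--manifold, so $U_i=0$ for $i\ge n$, and in particular $U_{d-1}=0$. This excludes both cases and proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:group}]
A homomorphism $\G\to\aut(\Pi)$ gives an action by homotopy equivalences on the aspherical space. By Theorem \ref{thm}, a finite-index subgroup $\Lambda<\G$ acts trivially on $H_1(\Pi,\Q)$. It therefore acts trivially on the successive quotients of the rational lower central series $\Pi=\Pi_1>\Pi_2>\cdots$. So its image in each $\aut(\Pi/\Pi_c)$ is finitely generated, torsion-free and nilpotent. By (S), $\Lambda$ does not map onto $\Z$, so these images are trivial. As $\bigcap_c\Pi_c$ is trivial, $\Lambda$ acts trivially on $\Pi$.
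\end{proof}

\section{Alternative Hypotheses}\label{s:alt}

The rank of $G$ entered the argument only through (S), and the exclusion of factors of type $A_1$ was used only in Lemma \ref{l:orbit}. We have therefore proved the following.

\begin{theorem}\label{t:general}
Let $\G$ be a finitely generated group with a homomorphism to $\bG(\Q)$, where $\bG$ is a connected semisimple $\Q$--group, and suppose that {\rm(D)} and {\rm(S)} hold. Let $\G$ act by homotopy equivalences on a connected finite complex $X$. Let $V$ be a non-trivial irreducible quotient of the resulting representation of $\bG$ on $H_1(X,\Q)$, and let $d=\dim V$. Suppose that for every prime $p$, each non-zero vector of $V\otimes\Q_p$ has an orbit of dimension at least $3$.

Then $H_{d-1}(X,\Q)\ne0$ or $H_d(X,\Q)\ne0$. If $X$ is homotopy equivalent to a compact $n$--manifold, then $n\ge d$.
\end{theorem}

\begin{remark}
Conditions (D) and (S) pass to extensions of $\G$ by finite groups. If $\G$ acts by homeomorphisms on $M$ and $M'\to M$ is a connected finite cover, then the lifts to $M'$ of elements of $\G$ form an extension of a finite-index subgroup of $\G$ by a finite group. In the setting of Corollary \ref{c:manifold}, the group of lifts therefore acts through a finite group on $H_1(M',\Q)$ for every such $M'$.
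\end{remark}

\begin{remark}
Lattices in ${\rm{Sp}}(n,1)$ with $n\ge2$, and in $F_4^{-20}$, are arithmetic and satisfy (S) by the work of Corlette and Gromov--Schoen \cite{Co,GS}. Thus Theorem \ref{t:general} applies to them.

The theorem covers irreducible lattices in products of copies of $\SL(2,\R)$ and $\SL(2,\C)$ only when $V$ satisfies the condition on orbits. We do not know whether Theorem \ref{thm} holds for these lattices in general. When an orbit has dimension $2$, its size exactly balances the denominators in \eqref{e:mu}, and the proof of Proposition \ref{p:constant} breaks down.
\end{remark}

\begin{remark}
The restriction to first homology is necessary in the homotopy category, since $\SL(n,\Z)$ acts by homotopy equivalences on a wedge of $n$ two-dimensional spheres. For actions by homeomorphisms on manifolds, our method gives no information about higher homology, or about actions that are homotopically trivial.
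\end{remark}

\begin{thebibliography}{99}

\bibitem{AV} Y.~Amice and J.~V\'elu, \emph{Distributions $p$-adiques associ\'ees aux s\'eries de Hecke}, Ast\'erisque 24--25 (1975), 119--131.

\bibitem{AG} M.~Auslander and O.~Goldman, \emph{Maximal orders}, Trans. Amer. Math. Soc. 97 (1960), 1--24.

\bibitem{BL} H.~Bass and A.~Lubotzky, \emph{Linear-central filtrations on groups}, Contemp. Math. 169 (1994), 45--98.

\bibitem{Be} G.~M.~Bergman, \emph{The logarithmic limit-set of an algebraic variety}, Trans. Amer. Math. Soc. 157 (1971), 459--469.

\bibitem{BV} M.~R.~Bridson and K.~Vogtmann, \emph{Actions of automorphism groups of free groups on homology spheres and acyclic manifolds}, Comment. Math. Helv. 86 (2011), 73--90.

\bibitem{BW} M.~R.~Bridson and R.~D.~Wade, \emph{Actions of higher-rank lattices on free groups}, Compos. Math. 147 (2011), 1573--1580.

\bibitem{BFH} A.~Brown, D.~Fisher and S.~Hurtado, \emph{Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)}, Ann. of Math. 196 (2022), 891--940.

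\bibitem{BRW} A.~Brown, F.~Rodriguez Hertz and Z.~Wang, \emph{Global smooth and topological rigidity of hyperbolic lattice actions}, Ann. of Math. 186 (2017), 913--972.

\bibitem{Co} K.~Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. 135 (1992), 165--182.

\bibitem{DH} B.~Deroin and S.~Hurtado, \emph{Non left-orderability of lattices in higher rank semi-simple Lie groups}, arXiv:2008.10687.

\bibitem{EF} G.~Elencwajg and O.~Forster, \emph{Bounding cohomology groups of vector bundles on $\mathbb P_n$}, Math. Ann. 246 (1980), 251--270.

\bibitem{FM} B.~Farb and H.~Masur, \emph{Superrigidity and mapping class groups}, Topology 37 (1998), 1169--1176.

\bibitem{FS} B.~Farb and P.~Shalen, \emph{Lattice actions, $3$-manifolds and homology}, Topology 39 (2000), 573--587.

\bibitem{Fi} D.~Fisher, \emph{Groups acting on manifolds: around the Zimmer program}, arXiv:0809.4849.

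\bibitem{FW} D.~Fisher and K.~Whyte, \emph{Continuous quotients for lattice actions on compact spaces}, Geom. Dedicata 87 (2001), 181--189.

\bibitem{GoS} M.~Goldstein and W.~Schlag, \emph{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions}, Ann. of Math. 154 (2001), 155--203.

\bibitem{GS} M.~Gromov and R.~Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992), 165--246.

\bibitem{GHL} V.~Guirardel, C.~Horbez and J.~L\'ecureux, \emph{Cocycle superrigidity from higher rank lattices to $\out(F_N)$}, arXiv:2005.07477.

\bibitem{Ha} T.~Haettel, \emph{Hyperbolic rigidity of higher rank lattices}, with an appendix by V.~Guirardel and C.~Horbez, arXiv:1607.02004.

\bibitem{Ho} G.~Horrocks, \emph{Vector bundles on the punctured spectrum of a local ring}, Proc. London Math. Soc. 14 (1964), 689--713.

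\bibitem{KM} V.~A.~Kaimanovich and H.~Masur, \emph{The Poisson boundary of the mapping class group}, Invent. Math. 125 (1996), 221--264.

\bibitem{Ka} B.~Kalinin, \emph{Liv\v sic theorem for matrix cocycles}, Ann. of Math. 173 (2011), 1025--1042.

\bibitem{Kz} Y.~Katznelson, \emph{Ergodic automorphisms of $T^n$ are Bernoulli shifts}, Israel J. Math. 10 (1971), 186--195.

\bibitem{Lei} J.~Lei, \emph{Automorphisms of Bestvina--Brady groups: IA rigidity, arithmetic commensurability, and finiteness}, arXiv:2607.23380.

\bibitem{Ma} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{PS} C.~Peskine and L.~Szpiro, \emph{Dimension projective finie et cohomologie locale}, Publ. Math. IH\'ES 42 (1973), 47--119.

\bibitem{PR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{Wa} R.~D.~Wade, \emph{Johnson homomorphisms and actions of higher-rank lattices on right-angled Artin groups}, J. London Math. Soc. 88 (2013), 860--882.

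\end{thebibliography}

\end{document}
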